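\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,tikz-cd}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\Th}{\mathcal{T}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Vc}{\mathcal{V}}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\ran}{range}
\DeclareMathOperator{\dive}{div}

\title[Splines of degree $3r+1$]{Bivariate splines of degree $3r+1$\\
  on arbitrary triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that Schumaker's formula gives the dimension of the space of
  $C^r$ splines of degree $3r+1$ on every planar triangulation, for
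  every $r$. For general $r$, the formula was known only in higher
  degrees or in the absence of degenerate edges. The proof
  derives an incompatibility
  operator whose rank is the defect in the formula. An argument at an
  extreme point of the support then shows that this operator is zero.
\end{abstract}

\maketitle

\section{Introduction}

Many discrete differential complexes begin with a space of smooth
piecewise polynomials, and their exactness hinges on the dimension of
that space. Determining this dimension is an old problem, raised by
Strang~\cite{Strang} in connection with plate elements.

Let $\Sp^r_d(\Th)$ be the space of $C^r$ piecewise polynomials of
degree at most $d$ on a planar triangulation $\Th$. Following
Billera~\cite{Billera} and Schenck and Stillman~\cite{SchenckStillman},
one places it in the complex
\begin{equation}\label{eq:complex}
  0\longrightarrow \Sp^r_d(\Th)\longrightarrow \bigoplus_{T}\PP_d
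  \longrightarrow \bigoplus_{e}\PP_d/J_e
  \longrightarrow \bigoplus_{v}\PP_d/J_v\longrightarrow 0 .
\end{equation}
The sums run over triangles, interior edges and interior vertices,
whose numbers we denote by $\#_2$, $\#_1$ and $\#_0$. The space $J_e$
consists of the polynomials in $\PP_d$ that vanish on $e$ together with
their derivatives up to order $r$, and $J_v=\sum_{e\ni v}J_e$. The
complex is exact precisely when $\dim\Sp^r_d(\Th)$ equals
\begin{equation}\label{eq:L}
  \begin{aligned}
  L^r_d(\Th)={}&\chi\binom{d+2}{2}+\#_1\binom{d-r+1}{2}
  -\#_0\left[\binom{d+2}{2}-\binom{r+2}{2}\right]\\
  &+\sum_{v}\sum_{j=1}^{d-r}(r+j+1-jn_v)_+ .
  \end{aligned}
\end{equation}
Here $n_v$ counts the different slopes of the edges at the interior
vertex $v$, and $\chi=\#_2-\#_1+\#_0$, which is $1$ for a simply
connected polygon. Schumaker~\cite{Schumaker} showed that
\eqref{eq:L} is a lower bound for the dimension.

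Equality was proved by Morgan and Scott~\cite{MorganScott} for $r=1$
and $d\ge5$, by Alfeld and Schumaker~\cite{AS87} for $d\ge4r+1$, and by
Hong~\cite{Hong} for $d\ge3r+2$ (see also~\cite{IS,LaiSchumaker}). The
next degree, $d=3r+1$, is harder. Alfeld, Piper and
Schumaker~\cite{APS} settled it for $r=1$. For general $r$, Alfeld and
Schumaker~\cite{AS90} obtained equality when no edge is
\emph{degenerate}, i.e., when no edge lies directly between two
collinear edges at a vertex. This hypothesis excludes, for instance,
every mesh in which some triangle has been bisected at a point of an
interior edge. Whether it can be removed has, as far as we know,
remained open since 1990.

In this paper we remove it. Theorem~\ref{thm:main} states that
\[
  \dim\Sp^r_{3r+1}(\Th)=L^r_{3r+1}(\Th)
  \qquad\text{for every $r$ and every planar triangulation $\Th$.}
\]
The domain may have holes. As an application, we find the codimension
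of the range of the divergence in the associated smooth Stokes complex.

Our first reduction resembles the Bernstein-Gelfand-Gelfand (BGG) construction
\cite{AFW,ArnoldHu}, in the elementary form that Christiansen,
Gopalakrishnan, Guzm\'an and Hu~\cite{CGGH} used to build an elasticity
complex on Alfeld splits. They match two exact sequences through a
bijection and eliminate the matched spaces. This produces the
incompatibility operator, whose values are symmetric and divergence
free. Our diagram has the same shape, with two sequences formed from the
smoothness conditions of a spline, one assembled triangle by triangle
and the other vertex by vertex. The connecting map is bijective because
$d\ge3r+1$. The derived operator takes values that agree at the two
ends of each edge and balance at each vertex, and its rank is
$\dim\Sp^r_d-L^r_d$. In degree $3r+1$, nonzero values of this kind exist
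on the infinite equilateral mesh, so they cannot be excluded edge by
edge. We show that they cannot terminate at a convex corner.

Several related results mark the limits of such a theorem. Schenck and
Stiller~\cite{SchenckStiller} conjectured equality for $d\ge2r+1$. This
was disproved by Yuan and Stillman~\cite{YS}, and equality can fail in
degrees near $2.2\,r$~\cite{SSY}. Potu~\cite{Potu} has recently
announced a counterexample for $C^1$ cubics, by which $3r+1$ cannot be
replaced with $3r$ for all $r$. We prove nothing about degrees
$d\le3r$. Splines of class $C^2$ are the subject of a recent preprint
of Wu and Deng~\cite{WuDeng}. We have not compared their results with
ours in detail, and claim no priority for the single value $r=2$.
Finally, splines of degree $3r+1$ do not have full approximation order
in general~\cite{deBoorJia}, so our theorem should not be expected to
come with a stable local basis.

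Section~\ref{sec:prelim} sets up the dual description of splines and
recalls the BGG elimination. Section~\ref{sec:sequences} introduces the
two sequences and the derived operator. Its local structure at edges
and vertices is found in Section~\ref{sec:local}.
Section~\ref{sec:corner}, the main step, rules out convex corners, and
Section~\ref{sec:global} draws the global conclusions.
Appendix~\ref{sec:sphere} shows that the theorem fails on the sphere.

\section{Preliminaries}\label{sec:prelim}

A triangulation $\Th$ is a finite set of closed triangles in $\R^2$,
any two of which are disjoint or meet in a common vertex or a common
edge. Let $\Omega$ be the interior of their union. Edges and vertices
that meet $\Omega$ are \emph{interior}, and the others are
\emph{boundary} edges and vertices. The elements of $\Sp^r_d(\Th)$ are
the piecewise polynomials in $C^r(\Omega)$. Equivalently, their jump
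across each interior edge $e$ lies in $J_e$. Throughout, $r\ge0$ and
$d\ge3r+1$.

We work with the dual of \eqref{eq:complex}, using polar
forms~\cite{Ramshaw}. Identify a point $x\in\R^2$ with
$(1,x)\in\R^3$, and let $\HH_k$ be the $k$th symmetric power of $\R^3$.
Vertices are thus linear elements of the polynomial ring
$\bigoplus_k\HH_k$, and the vertices of any triangle can serve as its
three variables. Regard $\PP_d$ as the forms of degree $d$ on $\R^3$,
on which a product of $d$ vectors acts by directional differentiation.
This identifies $\HH_d$ with the dual of $\PP_d$. For a triangle
$[x,y,z]$, the basis $x^ay^bz^c$ is dual, up to positive factors, to
the monomials in the barycentric coordinates. Hence the annihilators of
$J_e$, for $e=[x,y]$, and of $J_v$ are
\begin{equation}\label{eq:I}
  I_e=\spn\{x^ay^bz^c\in\HH_d:\ c\le r\},\qquad
  I_v=\bigcap_{e\ni v}I_e .
\end{equation}
The first formula also defines $I_e$ for boundary edges.

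Fix a vertex $x$. Every $y\in\R^3$ is a multiple of $x$ plus a vector
$u_y\in\{0\}\times\R^2$. If $y$ is a vertex, then $u_y=y-x$.
Accordingly, every $H\in\HH_k$ can be written as
\[
  H=\sum_{i=0}^k x^iH^{(i)},
\]
where $H^{(i)}$ is a binary form of degree $k-i$ in the vectors of
$\{0\}\times\R^2$. We call $H^{(i)}$ the $i$th \emph{layer} of $H$ at
$x$. Replacing $y,z$ by $u_y,u_z$ in \eqref{eq:I} does not change the
span. Thus $g\in I_{[x,y]}$ if and only if $u_y^{d-r-i}$ divides
$g^{(i)}$ for every $i<d-r$. Counting layer by layer gives
\begin{equation}\label{eq:dims}
  \dim I_e=\binom{d+2}{2}-\binom{d-r+1}{2},\qquad
  \dim I_v=\binom{r+2}{2}+\sum_{j=1}^{d-r}(r+j+1-jn_v)_+ .
\end{equation}

A \emph{cocycle} assigns to each oriented edge an element
$g_{xy}=-g_{yx}\in I_{[x,y]}$, in such a way that
\begin{equation}\label{eq:cocycle}
  g_{xy}+g_{yz}+g_{zx}=0\qquad\text{for each triangle }[x,y,z].
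\end{equation}
Let $\Zc_1$ be the space of cocycles that vanish on boundary edges. Let
$\Vc_0=\prod_vI_v$, taken over interior vertices, and define
$S_0:\Vc_0\to\Zc_1$ by $(S_0h)_{xy}=h_y-h_x$, where $h=0$ at boundary
vertices.

\begin{lemma}\label{lem:defect}
  We have $\dim\Sp^r_d(\Th)=L^r_d(\Th)+\dim(\Zc_1/\ran S_0)$.
\end{lemma}
\begin{proof}
  The transpose of the middle map of \eqref{eq:complex} sends
  $g\in\prod_eI_e$ to the sums in \eqref{eq:cocycle}, so its kernel is
  $\Zc_1$. Therefore
  \[
    \dim\Sp^r_d(\Th)=\#_2\binom{d+2}{2}-\sum_e\dim I_e+\dim\Zc_1 .
  \]
  The map $S_0$ is injective, since every vertex is joined by a path of
  edges to a boundary vertex. Now use \eqref{eq:dims}.
\end{proof}

The following is the part of \cite[Proposition~2.3]{CGGH} that we need.
Consider a commuting diagram of linear maps
\begin{equation}\label{eq:diagram}
  \begin{tikzcd}[column sep=large]
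    0\arrow[r] & \Zc_1\arrow[r,"R_1"] & \Zc_2\arrow[r,"R_2"] & \Zc_3\\
    \Vc_0\arrow[r,"D_0"']\arrow[ru,"S_0"]
    & \Vc_1\arrow[r,"D_1"']\arrow[ru,"S_1"]
    & \Vc_2\arrow[ru,"S_2"] &
  \end{tikzcd}
\end{equation}

\begin{proposition}\label{prop:bgg}
  Suppose that the rows of \eqref{eq:diagram} are exact and that $S_1$
  is bijective. Then $\inc=D_1S_1^{-1}R_1$ satisfies
  $\ker(\inc)=\ran S_0$ and $S_2\inc=0$.
\end{proposition}
\begin{proof}
  We have $\inc S_0=D_1D_0=0$ and $S_2\inc=R_2R_1=0$. If $\inc g=0$,
  then $S_1^{-1}R_1g=D_0h$ for some $h\in\Vc_0$. Hence $R_1g=R_1S_0h$,
  and $g=S_0h$ because $R_1$ is injective.
\end{proof}

\section{Two exact sequences}\label{sec:sequences}

In this section we supply the remaining spaces of \eqref{eq:diagram}.
Orient each edge $e=[x,y]$, and write $T$ and $T'$ for the triangles to
its left and right. At a boundary edge, any term belonging to the
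missing triangle is understood to be zero.

\subsection{The sequence of cocycles}

Let $\Zc_2$ be the product, over all triangles, of the spaces of
cocycles on a single triangle. Let $\Zc_3=\prod_eI_e$, taken over all
edges. The map $R_1$ restricts a cocycle to each triangle, and
\[
  (R_2g)_e=g^T_{xy}-g^{T'}_{xy}.
\]
The top row is exact by the definition of $\Zc_1$.

\subsection{The sequence of corner forms}

For a triangle $T=[x,y,z]$, put $I_{T,x}=I_{[x,y]}\cap I_{[x,z]}$. By
\eqref{eq:I}, every $h_{T,x}\in I_{T,x}$ factors as
\begin{equation}\label{eq:corner}
  h_{T,x}=x^{d-2r}H_{T,x},\qquad
  H_{T,x}\in\spn\{x^{2r-b-c}y^bz^c:\ 0\le b,c\le r\}.
\end{equation}
We call $H_{T,x}$ a \emph{corner form}. Its layers at $x$ have the shape
\begin{equation}\label{eq:layer}
  H_{T,x}^{(i)}=(u_yu_z)^{r-i}A,\qquad \deg A=i,\qquad 0\le i\le r .
\end{equation}
Let $\Vc_1$ be the product of all the spaces $I_{T,x}$. Let $\Vc_2$
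contain one copy of $I_e$ for each endpoint of each edge $e$. Define
\[
  (D_0h)_{T,x}=h_x,\qquad (D_1h)_{e,x}=h_{T,x}-h_{T',x}.
\]
If $D_1h=0$, then $h_{T,x}$ does not change as $T$ turns about $x$. At
an interior vertex the common value lies in $I_x$. At a boundary vertex
it is zero, since turning about $x$ leads to a boundary edge. So the
bottom row is exact.

\subsection{The derived operator}

The diagram commutes with the connecting maps
\[
  (S_1h)^T_{xy}=h_{T,y}-h_{T,x},\qquad (S_2k)_e=k_{e,y}-k_{e,x}.
\]

\begin{lemma}\label{lem:bijective}
  The map $S_1$ is bijective. If $(S_1h)^T_{xy}=0$, then
  $h_{T,x}=h_{T,y}=0$.
\end{lemma}
\begin{proof}
  The three spaces $I_e$ of a triangle are spanned by monomials in its
  vertices. Since $d>3r$, no monomial lies in all three. A monomial
  lying in only one cannot occur in a cocycle. A monomial lying in
  exactly two, say in $I_{T,x}$, occurs with opposite coefficients in
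  $g_{xy}$ and $g_{zx}$, and these determine its coefficient in
  $h_{T,x}$. The last claim holds because $I_{T,x}$ and $I_{T,y}$ have
  no monomial in common.
\end{proof}

By Lemma~\ref{lem:defect} and Proposition~\ref{prop:bgg},
\begin{equation}\label{eq:rank}
  \dim\Sp^r_d(\Th)-L^r_d(\Th)=\operatorname{rank}(\inc).
\end{equation}
Fix $g\in\Zc_1$ from now on, and let $H_{T,x}$ be the corner forms of
$S_1^{-1}R_1g$. By Lemma~\ref{lem:bijective}, the two corner forms
adjoining a boundary edge vanish, and so does $\inc g$ on that edge. On
an interior edge $e=[x,y]$, the identity $S_2\inc g=0$ says that
$\inc g$ has the same value at both endpoints. By \eqref{eq:corner},
this value is divisible by both $x^{d-2r}$ and $y^{d-2r}$. Hence there
is a form $\kappa_e$ of degree $4r-d\le r-1$ such that
\begin{equation}\label{eq:jump}
  H_{T,x}-H_{T',x}=y^{d-2r}\kappa_e,\qquad
  H_{T,y}-H_{T',y}=x^{d-2r}\kappa_e .
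\end{equation}
If $4r-d<0$, this means $\kappa_e=0$. Call $e$ \emph{active} if
$\kappa_e\ne0$, and call a vertex active if it lies on an active edge.
Our task is to show that no edge is active.

\section{Local structure of the incompatibility}\label{sec:local}

Let $e=[x,y]$ be an interior edge with triangles $T=[x,y,z]$ and
$T'=[x,y,z']$. Multiplying vertices by positive scalars does not affect
the spaces in \eqref{eq:corner}, and only rescales $\kappa_e$. We may
therefore assume that
\begin{equation}\label{eq:quad}
  z+z'=\alpha x+\beta y .
\end{equation}
The edge is \emph{degenerate at $x$} if $z,x,z'$ are collinear, i.e.,
if $\beta=0$. It is degenerate at $y$ if $\alpha=0$.

Lemmas~\ref{lem:edge} and~\ref{lem:vertex} below play the role, in dual
form, of the Bernstein-B\'ezier arguments in \cite{Hong,IS,AS90}. They
rest on the classical integral formula for Pad\'e approximants of a
power.

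\begin{lemma}\label{lem:pade}
  Let $A$ and $B$ be polynomials in $t$ of degree at most $i\le r$.
  Suppose that $E=A-(1-t)^{r-i}B$ is nonzero and divisible by
  $t^{2i+1}$. Then $r\ge2i+1$, the polynomial $E$ is not divisible by
  $t^{2i+2}$, and
  \[
    A(t)=C\int_0^1(t-\tau)^i\,d\pi(\tau),\qquad C\ne0,
  \]
  where $\pi$ is the probability measure on $(0,1)$ with density
  proportional to $\tau^i(1-\tau)^{r-2i-1}$.
\end{lemma}
\begin{proof}
  Since $\deg E\le r$, we have $r\ge2i+1$. The derivative of $E$ of
  order $i+1$ has degree at most $r-i-1$, and it is divisible by $t^i$
  and by $(1-t)^{r-2i-1}$. So it is a constant multiple of their
  product. By Taylor's formula,
  \[
    E(t)=C'\int_0^t(t-\tau)^i\tau^i(1-\tau)^{r-2i-1}\,d\tau,
    \qquad C'\neq0 .
  \]
  This vanishes at $0$ to order exactly $2i+1$. Split the integral at
  $\tau=1$. The part from $1$ to $t$ is divisible by $(1-t)^{r-i}$. The
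  part from $0$ to $1$ is thus congruent to $A$ modulo $(1-t)^{r-i}$.
  Both have degree at most $i<r-i$, so they are equal.
\end{proof}

\subsection{Edges}

\begin{lemma}\label{lem:edge}
  Let $e=[x,y]$ be active. Then $d=3r+1$, and $e$ is degenerate at
  neither endpoint. The highest powers of $x$ and of $y$ dividing
  $\kappa_e$ have the same exponent $i$, and $2i<r$. Moreover, the form
  $A$ in \eqref{eq:layer} for this $i$ is
  \begin{equation}\label{eq:A}
    A=C\int_0^1(\beta u_y-\tau u_z)^i\,d\pi(\tau),\qquad C\ne0 .
  \end{equation}
\end{lemma}
\begin{proof}
  Let $i$ and $j$ be the exponents for $x$ and $y$. Both are at most
  $r-1$. Take the $i$th layer at $x$ of the first identity in
  \eqref{eq:jump}, and cancel $u_y^{r-i}$. With $A'$ denoting the form
  in \eqref{eq:layer} for $T'$, we get
  \begin{equation}\label{eq:row}
    u_z^{r-i}A-u_{z'}^{r-i}A'=u_y^{d-3r+i}\,\kappa_e^{(i)}\ne0 .
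  \end{equation}
  If $\beta=0$, the left side is $u_z^{r-i}$ times a form of degree
  $i$. It cannot then be divisible by $u_y^{i+1}$. So $\beta\neq0$, and
  by symmetry $\alpha\ne0$.

  Suppose first that $j\ge i$. Since $u_y^j$ divides $\kappa_e^{(i)}$,
  the form \eqref{eq:row} is divisible by $u_y^{d-3r+i+j}$. Divide it by
  $u_z^r$ and put $t=\beta u_y/u_z$, so that $u_{z'}=-(1-t)u_z$.
  Lemma~\ref{lem:pade} applies and gives $d-3r+i+j\le2i+1$. Hence
  $d=3r+1$ and $j=i$. The same lemma gives $2i<r$ and \eqref{eq:A}. If
  instead $j<i$, the argument at $y$ gives $i=j$, a contradiction.
\end{proof}

We call $i$ the \emph{level} of the active edge. For the rest of this
section and the next, $d=3r+1$.

The next lemma records what the two endpoints of an edge impose on each
other. Write
\[
  H_{T,x}=\sum_{k=0}^rP_k^+z^{r-k},\qquad
  (-1)^rH_{T',x}=\sum_{k=0}^rP_k^-\,(z')^{r-k},\qquad
  \Delta_k=P_k^+-P_k^- .
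\]
By \eqref{eq:corner}, $P_k^\pm$ is a form in $x$ and $y$ of degree
$r+k$ that is divisible by $x^k$. Put $m=(z+z')/2=(\alpha x+\beta y)/2$.

\begin{lemma}\label{lem:identities}
  Let $r\ge2$ and let $e$ be active. Then the following hold.
  \begin{enumerate}
  \item\label{it:0} $P_0^+=P_0^-$.
  \item\label{it:1} $2rmP_0^++P_1^++P_1^-$ is a constant multiple of
    $y^{r+1}$.
  \item\label{it:2} $\Delta_1\equiv0\pmod{x^2}$.
  \item\label{it:3} If $r\ne3$, then
    $\frac2r\,m\Delta_1+\Delta_2\equiv0\pmod{x^3}$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Put $w=(z-z')/2$. Then $x,y,w$ is a basis of $\R^3$, with $z=m+w$ and
  $z'=m-w$. Write $\kappa_e=\sum_{l=1}^rK_lw^{r-l}$, where $K_l$ is a
  form in $x,y$ of degree $l-1$, and set $K_0=0$. The coefficient of
  $w^{r-l}$ in the first identity of \eqref{eq:jump} is
  \begin{equation}\label{eq:coeff}
    \sum_{k=0}^l\binom{r-k}{l-k}m^{l-k}
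    \bigl(P_k^+-(-1)^lP_k^-\bigr)=y^{r+1}K_l,\qquad 0\le l\le r .
  \end{equation}
  The second identity of \eqref{eq:jump} gives equations of the same
  type with $x$ and $y$ exchanged, and with the \emph{same} $K_l$.

  The cases $l=0$ and $l=1$ are \eqref{it:0} and \eqref{it:1}. For
  $l=2$, the left side is $(r-1)m\Delta_1+\Delta_2$, which is divisible
  by $x$. So $x$ divides $K_2$, and by symmetry so does $y$. Since $K_2$
  is linear, it vanishes:
  \begin{equation}\label{eq:l2}
    (r-1)m\Delta_1+\Delta_2=0 .
  \end{equation}
  As $\beta\ne0$, this proves \eqref{it:2}. It also proves \eqref{it:3}
  when $r=2$.

  Let $r\ge4$ and $l=4$. By \eqref{it:0} and \eqref{it:2}, the left
  side of \eqref{eq:coeff} is divisible by $x^2$. So $x^2$ divides
  $K_4$, and by symmetry (using $\alpha\neq0$) so does $y^2$. Since
  $K_4$ is cubic, it vanishes. Reducing modulo $x^3$ and cancelling
  $\binom{r-2}{2}m^2$ gives
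  $\frac{r-1}{3}m\Delta_1+\Delta_2\equiv0$. Together with
  \eqref{eq:l2}, this shows that $x^3$ divides both $\Delta_1$ and
  $\Delta_2$, and \eqref{it:3} follows.
\end{proof}

\subsection{Vertices}

\begin{lemma}\label{lem:vertex}
  Let $x$ be an active vertex, and let $i$ be the least level of an
  active edge at $x$. Then $x$ is interior, and $H^{(i)}_{T,x}\ne0$ for
  every triangle $T$ at $x$. An edge at $x$ is active if and only if it
  is not degenerate at $x$, and every active edge at $x$ has level $i$.
\end{lemma}
\begin{proof}
  Across any interior edge $[x,y]$, the $i$th layer of the corner forms
  at $x$ jumps by a multiple of $u_y^{r+1}$. The jump is nonzero exactly
  when the edge is active of level $i$.

  If $H^{(i)}_{T,x}=0$, then $H^{(i)}_{T',x}$ is divisible by
  $u_y^{r+1}u_{z'}^{r-i}$. Its degree is only $2r-i$, so it vanishes
  too. Thus a zero layer spreads to every triangle that can be reached
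  by turning about $x$. It therefore cannot occur in any triangle
  reached from an edge of level $i$. Corner forms vanish next to
  boundary edges, so $x$ is interior and no $i$th layer at $x$ is zero.

  Suppose the jump vanishes across an edge that is not degenerate at
  $x$. Then $u_y,u_z,u_{z'}$ are pairwise independent, and
  $H^{(i)}_{T,x}$ is divisible by $(u_yu_zu_{z'})^{r-i}$. This is
  impossible, because $2i<r$ gives $3(r-i)>2r-i$. So every such edge is
  active of level $i$. Degenerate edges are inactive by
  Lemma~\ref{lem:edge}.
\end{proof}

If $\Th$ has no degenerate edges, Lemma~\ref{lem:vertex} already
carries activity from vertex to vertex until it reaches the boundary,
which is impossible. This recovers the result of \cite{AS90}.
Degenerate edges can block the propagation, and we turn to them next.

\section{Convex corners}\label{sec:corner}

This section proves the following statement.

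\begin{proposition}\label{prop:corner}
  Let $r\ge2$. The active edges at an active vertex $x$ do not all
  point into an open half-plane bounded by a line through $x$.
\end{proposition}

We suppose that they do, and derive a contradiction in three steps.

\subsection{Geometry of the corner}

The jumps around $x$ sum to zero, so at least two edges at $x$ are
active. List the active edges counterclockwise within the half-plane as
$e_1,\dots,e_N$. An edge lying between $e_1$ and $e_N$ cannot be
degenerate at $x$. By Lemma~\ref{lem:vertex}, the edges $e_1,\dots,e_N$
are therefore consecutive, and all the other edges are degenerate at
$x$.

These other edges subdivide the angle from $e_N$ to $e_1$, which lies
strictly between $\pi$ and $2\pi$. There is at least one of them, and
any two adjacent angles of the subdivision sum to $\pi$. One such edge
would make the total $\pi$, and three or more would make it at least
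$2\pi$. So there are exactly two. We call them $e_{N+1}$ and $e_0$, so
that the counterclockwise order is $e_0,e_1,\dots,e_{N+1}$. Then $e_0$
is opposite to $e_N$, and $e_{N+1}$ is opposite to $e_1$. Since $e_1$
is not degenerate at $x$, we have $N\ge3$.

Let $y_j$ be the other endpoint of $e_j$, and put $u_j=u_{y_j}$.
Multiply the $y_j$ successively by positive scalars so that
$\det(u_j,u_{j+1})=1$ for $0\le j\le N$. Then
\begin{equation}\label{eq:rec}
  y_{j-1}+y_{j+1}=\alpha_jx+\beta_jy_j,\qquad
  \beta_j=\det(u_{j-1},u_{j+1})>0,\qquad 1\le j\le N .
\end{equation}
Moreover, there is a $c>0$ such that
\begin{equation}\label{eq:opposite}
  u_N=-c\,u_0,\qquad u_{N+1}=-c^{-1}u_1 .
\end{equation}
The two factors are reciprocal because
$\det(u_N,u_{N+1})=\det(u_0,u_1)$. Let $H_j$ be the corner form at $x$
of the triangle between $e_j$ and $e_{j+1}$. Since $e_{N+1}$ and $e_0$
are inactive,
\begin{equation}\label{eq:closing}
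  H_N=H_0 .
\end{equation}

\subsection{The level}

\begin{lemma}\label{lem:level}
  The edges $e_1,\dots,e_N$ have level zero.
\end{lemma}
\begin{proof}
  Suppose their common level is $i\ge1$. Write
  $H_1^{(i)}=(u_1u_2)^{r-i}A$. Applying \eqref{eq:A} on $e_1$ and on
  $e_2$ gives
  \[
    A=C\int_0^1(\beta_1u_1-\tau u_2)^i\,d\pi(\tau)
     =C'\int_0^1(\beta_2u_2-\tau u_1)^i\,d\pi(\tau),\qquad CC'\ne0 .
  \]
  Comparing the coefficients of $u_1^i$ and of $u_2^i$ yields
  \[
    (\beta_1\beta_2)^i=\Bigl(\int_0^1\tau^i\,d\pi(\tau)\Bigr)^2<1 .
  \]
  On the other hand, $\beta_1\beta_2-1=\det(u_0,u_3)$ by
  \eqref{eq:rec}. This is nonnegative, because $N\ge3$ and so the angle
  from $u_0$ to $u_3$ is at most $\pi$.
\end{proof}

\subsection{The next two layers}

By Lemmas~\ref{lem:vertex} and~\ref{lem:level}, no $H_j$ vanishes
modulo $x$. For $0\le j\le N$ we can thus write, modulo $x^3$,
\begin{equation}\label{eq:expansion}
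  H_j\equiv a_j(y_jy_{j+1})^r\left[1
    +x\Bigl(\frac{\rho_j}{y_j}+\frac{\rho_{j+1}}{y_{j+1}}\Bigr)
    +x^2\Bigl(\frac{\phi_j}{y_j^2}+\frac{\psi_j}{y_jy_{j+1}}
    +\frac{\phi_{j+1}}{y_{j+1}^2}\Bigr)\right],\qquad a_j\ne0 .
\end{equation}
The notation is justified by Lemma~\ref{lem:identities}\eqref{it:0},
applied on $e_j$ with $z=y_{j+1}$ and $z'=y_{j-1}$. It shows that the
coefficients $\rho_j$ and $\phi_j$ are the same in $H_{j-1}$ and $H_j$,
and that $a_j=(-1)^ra_{j-1}$. On $e_j$ we then have, modulo $x^3$,
\begin{gather*}
  P_0^\pm\equiv a_j(y_j^r+\rho_jxy_j^{r-1}+\phi_jx^2y_j^{r-2}),\qquad
  P_2^\pm\equiv a_j\phi_{j\pm1}x^2y_j^r,\\
  P_1^+\equiv a_j(\rho_{j+1}xy_j^r+\psi_jx^2y_j^{r-1}),\qquad
  P_1^-\equiv a_j(\rho_{j-1}xy_j^r+\psi_{j-1}x^2y_j^{r-1}).
\end{gather*}
Put $\tilde\phi_j=\phi_j-\rho_j^2$ and
$\tilde\psi_j=\psi_j-\rho_j\rho_{j+1}$. For $1\le j\le N$, the other
parts of Lemma~\ref{lem:identities} give
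\begin{subequations}\label{eq:system}
  \begin{align}
    \rho_{j+1}&=\rho_{j-1},\label{eq:sa}\\
    r(\alpha_j+\beta_j\rho_j)+2\rho_{j+1}&=0,\label{eq:sb}\\
    r\beta_j\tilde\phi_j+\tilde\psi_j+\tilde\psi_{j-1}&=0,\label{eq:sc}\\
    \tfrac1r\beta_j(\tilde\psi_j-\tilde\psi_{j-1})
    +\tilde\phi_{j+1}-\tilde\phi_{j-1}&=0
    \qquad\text{if }r\ne3.\label{eq:sd}
  \end{align}
\end{subequations}
Indeed, \eqref{eq:sa} is part~\eqref{it:2}, and \eqref{eq:sb} is the
coefficient of $xy_j^r$ in part~\eqref{it:1}. The coefficient of
$x^2y_j^{r-1}$ there is
$r(\alpha_j\rho_j+\beta_j\phi_j)+\psi_j+\psi_{j-1}=0$. Eliminating
$\alpha_j$ turns it into \eqref{eq:sc}. Finally, \eqref{eq:sd} is
part~\eqref{it:3} combined with \eqref{eq:sa}.

To use \eqref{eq:closing}, we remove the first-order terms from
\eqref{eq:expansion}. Let
\[
  Y_j=y_j+\frac{\rho_j}{r}\,x,\qquad
  \gamma_j=\phi_j-\frac{r-1}{2r}\rho_j^2
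  =\tilde\phi_j+\frac{r+1}{2r}\rho_j^2 .
\]
Then, modulo $x^3$,
\begin{equation}\label{eq:expansionY}
  H_j\equiv a_j(Y_jY_{j+1})^r\left[1
    +x^2\Bigl(\frac{\gamma_j}{Y_j^2}+\frac{\tilde\psi_j}{Y_jY_{j+1}}
    +\frac{\gamma_{j+1}}{Y_{j+1}^2}\Bigr)\right].
\end{equation}

\begin{lemma}\label{lem:closing}
  The product $rN$ is even, and
  \begin{equation}\label{eq:match}
    Y_N=-c\,Y_0,\qquad Y_{N+1}=-c^{-1}Y_1,\qquad\gamma_N=c^2\gamma_0 .
  \end{equation}
\end{lemma}
\begin{proof}
  By \eqref{eq:opposite}, $Y_N=-c(Y_0+\epsilon x)$ and
  $Y_{N+1}=-c^{-1}(Y_1+\epsilon'x)$ for some scalars
  $\epsilon,\epsilon'$. Insert \eqref{eq:expansionY} into
  \eqref{eq:closing} and expand in the basis $x,Y_0,Y_1$. The terms free
  of $x$ give $a_N=a_0$, so $(-1)^{rN}=1$. The terms linear in $x$ give
  $\epsilon Y_1+\epsilon'Y_0=0$, so $\epsilon=\epsilon'=0$. The
  coefficient of $x^2Y_0^{r-2}Y_1^r$ now gives $c^{-2}\gamma_N=\gamma_0$.
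\end{proof}

\begin{lemma}\label{lem:sign}
  All the $\rho_j$ are negative.
\end{lemma}
\begin{proof}
  Each $y_j$ has positive first coordinate. Taking first coordinates in
  $Y_N+cY_0=0$ and $cY_{N+1}+Y_1=0$ gives
  \begin{equation}\label{eq:ineq}
    \rho_N+c\rho_0<0,\qquad c\rho_{N+1}+\rho_1<0 .
  \end{equation}
  By \eqref{eq:sa}, $\rho_j$ depends only on the parity of $j$. If $N$
  is even, the claim follows from \eqref{eq:ineq}.

  Let $N$ be odd. Then $r$ is even, so \eqref{eq:sd} holds. Consider the
  binary quadratic forms
  \[
    G_j=\tilde\phi_{j+1}u_j^2+\tfrac2r\tilde\psi_ju_ju_{j+1}
    +\tilde\phi_ju_{j+1}^2,\qquad 0\le j\le N .
  \]
  Writing $u_{j\pm1}=\frac12\beta_ju_j\pm w$, we find
  \[
    G_j-G_{j-1}
    =\Bigl[\tfrac1r\beta_j(\tilde\psi_j-\tilde\psi_{j-1})
      +\tilde\phi_{j+1}-\tilde\phi_{j-1}\Bigr]u_j^2
    +\tfrac2r\Bigl[r\beta_j\tilde\phi_j+\tilde\psi_j
      +\tilde\psi_{j-1}\Bigr]u_jw .
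  \]
  This vanishes by \eqref{eq:sc} and \eqref{eq:sd}. Hence $G_N=G_0$. By
  \eqref{eq:opposite}, the coefficient of $u_1^2$ in this identity gives
  $\tilde\phi_N=c^2\tilde\phi_0$. Subtracting from
  $\gamma_N=c^2\gamma_0$ leaves $\rho_N^2=c^2\rho_0^2$. In view of
  \eqref{eq:ineq}, we must have $\rho_N=c\rho_0<0$. Since $0$ and $N$
  have different parity, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:corner}]
  By \eqref{eq:rec}, \eqref{eq:sa} and \eqref{eq:sb},
  \[
    Y_{j+1}+Y_{j-1}-\beta_jY_j=-\frac{r+1}{r}\,\beta_j\rho_j\,x,
    \qquad 1\le j\le N .
  \]
  Take the cross product in $\R^3$ with $Y_j$ and sum over $j$. The left
  side telescopes to $Y_N\times Y_{N+1}-Y_0\times Y_1$, which is zero by
  \eqref{eq:match}. Since $Y_j\times x=u_j\times x$, we obtain
  \[
    \sum_{j=1}^N\beta_j\rho_j\,u_j=0 .
  \]
  All the coefficients are negative, by \eqref{eq:rec} and
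  Lemma~\ref{lem:sign}. But $u_1,\dots,u_N$ lie in an open half-plane.
  This is a contradiction.
\end{proof}

\section{Global exactness}\label{sec:global}

\begin{theorem}\label{thm:main}
  Let $\Th$ be any planar triangulation, let $r\ge0$, and let
  $d\ge3r+1$. Then the complex \eqref{eq:complex} is exact, and
  \[
    \dim\Sp^r_d(\Th)=L^r_d(\Th).
  \]
\end{theorem}
\begin{proof}
  Suppose that some $g\in\Zc_1$ has an active edge. By
  Lemma~\ref{lem:edge}, $d=3r+1$ and $r\ge1$.

  Let $r\ge2$, and let $x$ be an extreme point of the convex hull of the
  finitely many active vertices. All other active vertices lie strictly
  on one side of some line through $x$. This contradicts
  Proposition~\ref{prop:corner}.

  The case $r=1$ is the theorem of Alfeld, Piper and
  Schumaker~\cite{APS}, and we include a short proof. The active edges
  form a planar graph, so some active vertex $x$ has only $k\le5$ active
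  edges $[x,y_j]$. The $\kappa_e$ are now scalars, and summing
  \eqref{eq:jump} around $x$ gives
  \[
    \sum_{j=1}^kc_jy_j^2=0,\qquad c_j\ne0 .
  \]
  In particular $k\ge3$. Suppose the $y_j$ are not collinear. Then two
  lines cover all of them but one, and miss that one. (If three of the
  points are collinear, use their line as one of the two. Otherwise,
  single out any point and pair off the rest.) Applying the relation to
  the product of the two corresponding affine functions gives $c_j=0$
  for that point, which is false. So the $y_j$ lie on a line, and this
  line misses $x$ because $k\ge3$. Edges between the $[x,y_j]$ are not
  degenerate at $x$, hence are active by Lemma~\ref{lem:vertex}. Thus
  three consecutive neighbors of $x$ are among the $y_j$. The middle one
  of their three edges is active and degenerate at its other endpoint,
  contradicting Lemma~\ref{lem:edge}.

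  Hence $\inc=0$, and \eqref{eq:rank} gives the dimension. We have also
  shown that $S_0$ is injective with range $\Zc_1$, which is the
  exactness of the transpose of \eqref{eq:complex}.
\end{proof}

Let $\Sp^{-1}_d(\Th)$ denote the discontinuous piecewise polynomials.
The following consequence extends to all orders of smoothness the
count of singular vertices in the theory of Scott and
Vogelius~\cite{SV}, which is the case $r=1$.

\begin{corollary}
  Let $\Th$ triangulate a simply connected polygon, and let $r\ge1$ and
  $d\ge3r+1$. The codimension of the range of
  \[
    \dive:[\Sp^{r-1}_{d-1}(\Th)]^2\longrightarrow\Sp^{r-2}_{d-2}(\Th)
  \]
  is the number of interior vertices $v$ for which $n_v-1$ divides $r$.
\end{corollary}
\begin{proof}
  The kernel consists of the rotated gradients of $\Sp^r_d(\Th)$. By
  Theorem~\ref{thm:main}, whose dimension formula is trivially valid for
  smoothness $-1$, the codimension is
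  $L^r_d-2L^{r-1}_{d-1}+L^{r-2}_{d-2}-1$. In \eqref{eq:L}, the first
  term contributes $1$ to this second difference, and the next two
  contribute $0$. With $k=r-j(n_v-1)$, each term of the last sum
  contributes $(k+1)_+-2k_++(k-1)_+$. This equals $1$ if $k=0$, and
  vanishes otherwise.
\end{proof}

\appendix

\section{A spherical counterexample}\label{sec:sphere}

Homogeneous splines on a triangulation of the sphere also give rise to
the complex \eqref{eq:complex}. The vertices are now unit vectors in
$\R^3$, and there is no boundary. Alfeld, Neamtu and
Schumaker~\cite{ANS} proved the dimension formula \eqref{eq:L}, with
$\chi=2$, for $d\ge3r+2$. For $d\ge3r+1$, the construction of
Section~\ref{sec:sequences} and the identity \eqref{eq:rank} carry over
unchanged. (The map $S_0$ is still injective, because the three spaces
$I_e$ of a triangle intersect trivially.) But the active vertices no
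longer need to have a convex corner, and the theorem fails.

\begin{proposition}
  On the regular icosahedral triangulation of the sphere, the space of
  homogeneous $C^2$ splines of degree $7$ has dimension greater than
  $L^2_7$.
\end{proposition}
\begin{proof}
  On every edge, $z+z'=b(x+y)$ with $b=2\cos(2\pi/5)$. Let
  $\rho=-b/(1+b)$. For each corner $x$ of each triangle $T=[x,y,z]$, put
  \[
    H_{T,x}=b^{-1}f(y)f(z)+\rho^3x^3(y+z),\qquad
    f(y)=y^2+\rho xy+\rho^2x^2 .
  \]
  This is a corner form for $r=2$. We have
  $f(z)-f(z')=b(z-z')(y-\rho x)$ and $(y-\rho x)f(y)=y^3-\rho^3x^3$.
  Therefore
  \[
    h_{T,x}-h_{T',x}=x^3y^3(z-z').
  \]
  The right side is symmetric in $x$ and $y$, so $R_2S_1h=S_2D_1h=0$.
  Thus $S_1h=R_1g$ for a cocycle $g$, and $\inc g=D_1h\ne0$.
\end{proof}

With $b=1$, the same formulas give a cocycle with nonzero
incompatibility on the infinite equilateral triangulation of the plane.

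\end{document}
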